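\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ur}{\mathrm{ur}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title[$p$-adic Lie Extensions are not Large]{$p$-adic Lie Extensions of Number Fields are not Large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a Galois extension of a number field $k$, ramified at finitely many places, whose Galois group is a $p$-adic Lie group. We show that some smooth projective curve over $k$ has a rational point but only finitely many points over $L$. Thus $L$ is not large in the sense of Pop. This applies, for every prime $p$, to the field generated by the $p$-power torsion of any abelian variety over $k$. The proof rests on a Chabauty criterion that holds uniformly in all finite layers of $L/k$.
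\end{abstract}
\maketitle

\section{Introduction}

A field $L$ is \emph{large} (or \emph{ample}) if every smooth curve over $L$ with one $L$-rational point has infinitely many. The notion is due to Pop \cite{Pop}, who showed that over such a field every finite group is a Galois group over $L(t)$. Number fields are not large, while the field of all totally real numbers is. It is a basic problem to decide which of the infinite extensions of $\Q$ that arise in arithmetic are large; see the survey of Bary-Soroker and Fehm \cite{BF}. There are two main sources of infinite extensions that are not.

\smallskip

\noindent {\bf (a)} Over a large field of characteristic zero every non-zero abelian variety has infinite rank \cite{FP}. The theorems of Kato \cite{Kato} and Rohrlich \cite{Ro} therefore show that $\Q(\mu_{p^\infty})$ is not large. A conjecture of Mazur \cite{Mazur} would give the same for $k(\mu_{p^\infty})$, for every number field $k$. In non-abelian towers, however, ranks are often forced to be unbounded \cite{Harris}, \cite{CFKS}.

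\smallskip

\noindent {\bf (b)} One can start with a curve and build an infinite extension over which it gains no points, as Mazur and Rubin do in \cite{MR}. This gives no information about a field that is specified in advance.

\smallskip

We call $L/k$ a \emph{$p$-adic Lie extension} if it is Galois, $\Gal(L/k)$ is a $p$-adic Lie group, and only finitely many places of $k$ ramify in $L$. In this paper we settle the problem for all such extensions.

\begin{thm}\label{thm:main}
Let $p$ be a prime, $k$ a number field and $L/k$ a $p$-adic Lie extension. There is a smooth projective absolutely irreducible curve $C$ over $k$ such that $C(k)$ is non-empty and $C(L)$ is finite. In particular, $L$ is not large.
\end{thm}

The theorem applies to the field cut out by any finitely ramified continuous representation $\Gal(\overline{k}/k)\to\mathrm{GL}_n(\Q_p)$. Examples are $k(A[p^\infty])$ for an abelian variety $A/k$, the Kummer towers $k(\mu_{p^\infty},a^{1/p^\infty})$, and all $\Z_p^d$-extensions of $k$. Algebraic extensions of large fields are large \cite[Proposition 1.2]{Pop}, and every finite extension of $L$ lies in a $p$-adic Lie extension of $k$. So no subfield of a finite extension of $L$ is large either. We assume nothing about Selmer groups, class groups or $\mu$-invariants, and we do not need an abelian variety of finite rank over $L$.

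We use Chabauty's method for Weil restrictions, proposed by Wetherell and developed by Siksek \cite{Sik}. Siksek gives a criterion for a point to be the only rational point in its $p$-adic neighbourhood over one number field. Theorem~\ref{thm:crit} below is a criterion of this type for infinitely many fields at once. The method of shrinking a Selmer group by a ramified twist is that of Mazur and Rubin \cite{MR}. Comparing a point with its conjugate under the last ramification group is a device from the study of small heights \cite{AD}, \cite{Hab}.

The plan of the paper is as follows. Section~\ref{sec:heu} explains the argument informally. Section~\ref{sec:prelim} fixes notation and proves lemmas on ramification and on Iwasawa modules. Section~\ref{sec:chab} contains the Chabauty criterion. In Section~\ref{sec:twist} we construct abelian varieties that satisfy it, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main}.

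\section{A Heuristic Explanation}\label{sec:heu}

Let $C$ be a curve through the origin of an abelian variety $A$, and let $M$ run through the finite layers of $L$. The completions of $M$ have few extensions of degree prime to $p$ inside them. Because of this, after passing to a cover of $C$, all conjugates of all points of $C(M)$ are as close to the origin $p$-adically as we wish. Their logarithms then point almost along the tangent space of the Weil restriction of $C$ from $M$. If that space is transverse to the logarithms of $A(M)$, by a margin independent of $M$, then the origin is the only point.

The linear forms on the local points make up a module $Y$ over the Iwasawa algebra, and those that vanish on $A(L)$ make up a submodule. We obtain a uniform margin if finitely many such submodules together contain $p^aY$ for some $a$. We cannot make the quotient of $Y$ by any one of them small. But for a suitable twist of an elliptic curve by a character of large $p$-power order, multiplication by $p$ on this quotient behaves like a high power of the maximal ideal. Only a module killed by a power of $p$ can be a quotient for all of these twists, and the noetherian property lets us keep finitely many of them.

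One difficulty remains. This margin is measured against the lattice of logarithms of local points, while the error in replacing $C$ by its tangent is measured by the $p$-adic absolute value. In a wildly ramified tower these two norms are not uniformly comparable. We show that they are comparable on differences $\sigma P-P$, where $\sigma$ lies in the last ramification group.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $\ell=2$ if $p$ is odd, and $\ell=3$ if $p=2$. To prove Theorem~\ref{thm:main} we may enlarge $L$, so we suppose that $\mu_{\ell p}\subset L$. By \cite[Corollary 8.34]{DDMS} there is an open normal uniform pro-$p$ subgroup $H$ of $\Gal(L/k)$ that fixes $\mu_{\ell p}$. Let $d=\dim H$. We use the following notation throughout.

\medskip
\begin{tabular}{ll}
$G$ & the open normal subgroup $H^{p^d}$ of $\Gal(L/k)$,\\
$K$ & the fixed field of $G$, with absolute Galois group $G_K$,\\
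$M$ & a \emph{layer}: a field $K\subseteq M\subseteq L$, finite and Galois over $k$,\\
$v$, $w$ & a place of $K$ above $p$, and a place of $M$ or $L$ above $v$,\\
$M_v$ & the algebra $M\otimes_K K_v=\prod_{w\mid v}M_w$,\\
$K_v'$ & the unramified extension of $K_v$ of degree $\ell$,\\
$\q$ & a finite place of $K$ not above $p$,\\
$\Lambda$, $\m$ & the algebra $\Z_p[[G]]$ and its maximal ideal,\\
$R$, $\F$ & the ring $\Z[\zeta_\ell]$ and the field $R/pR$.
\end{tabular}
\medskip

\noindent The field $K$ is totally complex and Galois over $k$. Each $M/K$ is a $p$-extension. We normalize absolute values above $p$ by $\lvert p\rvert=1/p$.

\subsection{Ramification}
If $M_w/K_v$ is ramified, write $\Gamma(w)$ for its last non-trivial ramification group. We call $\sigma\in\Gal(M/K)$ \emph{deep at $v$} if $\sigma\neq1$ and $\sigma\in\Gamma(w)$ for some $w\mid v$.

\begin{lem}\label{lem:deep}
There is a constant $\rho_0<1$, independent of $M$, with the following property. If $\sigma$ is deep at $v$, then $\sigma$ has order $p$ and lies in $\Gamma(w)$ for \emph{every} $w\mid v$. Moreover, if $\sigma$ is extended to $M_wK_v'$ so as to fix $K_v'$, then
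\[
\lvert \sigma u/u-1\rvert\leq\rho_0\qquad\text{for all $u\in (M_wK_v')^\times$.}
\]
\end{lem}
\begin{proof}
Let $\Gamma$ be the inertia group of $M_w/K_v$, and let $\Gamma(w)=\Gamma_i$ with $i$ maximal. As $\Gamma$ is a $p$-group, $i\geq1$ and $\Gamma_i$ is elementary abelian.

In a finite powerful $p$-group $P$, the number of elements of order at most $p$ is $[P:P^p]$; see \cite{FA}. Apply this to the image $P$ of $H$ in $\Gal(M/k)$. We see that the centralizer of $\sigma$ in $P$ has index at most $p^d$. It therefore contains all $p^d$-th powers, and hence contains $\Gal(M/K)$. Since $\Gal(M/K)$ permutes the places above $v$ transitively, $\sigma$ lies in every $\Gamma(w)$.

Let $I$ be the inertia group of $L_w/K_v$, with upper ramification groups $I^s$. Let $J$ be an open uniform subgroup of $I$ and let $e=\ord_v(p)$. If $I$ is infinite, Sen's theorem \cite{Sen} gives a constant $c$ with $I^{ne+c}\subseteq J^{p^n}\subseteq I^{ne-c}$ for all large $n$. Hence, whether or not $I$ is finite, there is a $b$ with $[I^s:I^{s+2}]\leq b$ for all $s\geq0$. Let $s_0\geq1$ be the last upper break of $\Gamma$. Then $\Gamma^{s_0+1}=1$, so $\#\Gamma^{s}\leq b$ for $s\geq s_0-1$. Thus
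\[
i=\int_0^{s_0}[\Gamma:\Gamma^s]\,ds\geq \#\Gamma/b.
\]
The element $\sigma$ acts trivially on the integers of $M_wK_v'$ modulo the $(i+1)$-st power of the maximal ideal. So $\sigma u/u-1$ lies in the $i$-th power, and $\ord_v(\sigma u/u-1)\geq i/\#\Gamma\geq1/b$.
\end{proof}

\subsection{Iwasawa Modules}
Our choice of $G$ gives $[G,G]\subseteq G^{p^2}$; see \cite[Proposition 1.16, Theorem 3.6]{DDMS}. As $g^{p^2}-1\in\m^3$ for $g\in G$, we have $gh-hg\in\m^3$ for all $g,h\in G$. Thus $\gr\Lambda=\bigoplus\m^n/\m^{n+1}$ is a commutative $\F_p$-algebra generated by finitely many elements of degree $1$. Since $\Lambda$ is complete, it is noetherian. For a finitely generated $\Lambda$-module $X$ we have two further consequences.
\begin{enumerate}
\item[(i)] The length $h_X(n)$ of $X/\m^nX$ is a polynomial in $n$ for large $n$.
\item[(ii)] For a submodule $X'\subseteq X$ there is a $c$ such that $X'\cap\m^nX\subseteq\m^{n-c}X'$ for all $n\geq c$.
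\end{enumerate}
For (ii), give $X'$ the induced filtration, lift finitely many homogeneous generators of $\gr X'\subseteq\gr X$, and use completeness.

\begin{lem}\label{lem:alg}
Let $Z$ be a $\Lambda$-module. Suppose that, for arbitrarily large $b$, it is a subquotient of a finitely generated $\Lambda$-module $X$ with $pX\subseteq\m^bX$. Then $Z$ is killed by a power of $p$.
\end{lem}
\begin{proof}
The module $Z$ is finitely generated, so its $p$-power torsion has finite exponent. We may divide by that torsion. So suppose that $Z$ is non-zero and has no $p$-torsion. Then $Z$ is infinite, and $h_Z(n)\sim\alpha n^\delta$ with $\alpha>0$ and $\delta\geq1$. Applying (ii) to the submodule $pZ\cong Z$ of $Z$, we obtain
\[
h_{Z/pZ}(n)\leq h_Z(n)-h_Z(n-c)\leq\beta n^{\delta-1}
\]
for large $n$, where $c$ and $\beta$ depend only on $Z$.

Now take $b$ and $X$ as in the statement. Then $p^jX\subseteq\m^{bj}X$ for all $j$. By (ii) there is a $c'$ with $p^jZ\subseteq\m^{bj-c'}Z$ whenever $bj\geq c'$. Hence $p^j$ kills $Z/\m^nZ$ for $j=\lceil(n+c')/b\rceil$, and so $h_Z(n)\leq j\,h_{Z/pZ}(n)$. Letting $n\to\infty$ gives $\alpha\leq\beta/b$. This is false for large $b$.
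\end{proof}

\subsection{An Auxiliary Elliptic Curve}

\begin{lem}\label{lem:E}
There are an elliptic curve $E/K$, a character $\psi:G_K\to\mu_\ell\subset R^\times$ and a finite set $\Sigma$ of finite places with the following properties, where $W=E[p]\otimes\F(\psi)$.
\begin{enumerate}
\item[(E1)] $\Sigma$ contains the places above $p$, the places of bad reduction for $E$, and the places where $L/K$ or $\psi$ ramifies.
\item[(E2)] For $v\mid p$, the curve $E/K_v$ is a Tate curve, and $\psi$ cuts out $K_v'/K_v$.
\item[(E3)] $H^0(K_\q,W)=0$ for every $\q\in\Sigma$ not above $p$.
\item[(E4)] $E$ has no $K$-rational $p$-isogeny.
\item[(E5)] There are $\tau,\gamma\in G_K$, both fixing every extension of $K$ unramified outside $p$, such that $\tau$ is a non-trivial unipotent on $E[p]$ with $\psi(\tau)=1$, and $\gamma$ is trivial on $E[p]$ with $\psi(\gamma)\neq1$.
\end{enumerate}
\end{lem}
\begin{proof}
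Fix a place $\q_1\nmid p$. The $j$-invariants of curves with a $K$-rational $p$-isogeny form a thin set. By \cite[Theorem 3.5.3]{Serre} and weak approximation, there is a $j\in K$ outside this set with $\ord_{\q_1}j=-1$ and $\ord_vj<0$ for all $v\mid p$. Let $E$ be
\[
y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac{1}{j-1728}.
\]
This has invariant $j$, and is a Tate curve at $\q_1$ and above $p$.

Let $\Sigma_1$ consist of the places above $p$, those of bad reduction for $E$ and those ramified in $L/K$. Let $\q\in\Sigma_1$ be prime to $p$. There are at least $\ell^2\geq4$ characters $\psi_\q:G_{K_\q}\to\mu_\ell$, and $E[p]\otimes\F(\psi_\q)$ has non-zero invariants for at most two of them. Choose one of the others. By Kummer theory and weak approximation there is a global $\psi$ with these restrictions that satisfies (E2) and ramifies at some place $\q_2\notin\Sigma_1$.

Let $\Sigma$ be the union of $\Sigma_1$ and the places where $\psi$ ramifies. At places of $\Sigma\setminus\Sigma_1$, inertia acts on $W$ through non-trivial scalars, so (E3) holds. Since $\ord_{\q_1}j=-1$, some inertia element at $\q_1$ is a non-trivial unipotent on $E[p]$; let $\tau$ be its $\ell$-th power. Let $\gamma$ be an inertia element at $\q_2$ with $\psi(\gamma)\neq1$.
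\end{proof}

We fix these data. Let $O$ be a cyclotomic ring of integers and $\theta:G_K\to O^\times$ a character of finite order. Write $E\otimes O(\theta)$ for the twist of $E\otimes_\Z O$ by $\theta$. This is an abelian variety over $K$ with an action of $O$. Its geometric points are $E(\overline K)\otimes O$, on which $g\in G_K$ acts as $g\otimes\theta(g)$. Put
\[
B=E\otimes R(\psi).
\]

\section{Chabauty in All Layers at Once}\label{sec:chab}

Fix a place $v\mid p$. Let $\fb=\Lie(B)\otimes_KK_v$ and $\fb_M=\fb\otimes_{K_v}M_v$. To state our criterion we need two norms on $\fb_M$.

For the first, fix a basis of $\fb$. Let $\lvert x\rvert$ be the largest absolute value of a coordinate of $x\in\fb_M$ at a place $w\mid v$.

For the second, consider the $p$-adic logarithm $\log:B(M_v)\to\fb_M$. Its kernel is the torsion subgroup, and its image is a $\Z_p$-lattice $\cL(M)$. By (E2), and since $\mu_p\subset K$, the $G_{K_v}$-module $B[p]$ is an extension of $\F(\psi)$ by $\F(\psi)$. The character $\psi$ stays non-trivial over the $p$-extension $M_w$, so $B(M_v)$ has no $p$-torsion. Thus $\log$ identifies the pro-$p$ part of $B(M_v)$ with $\cL(M)$. Taking Galois invariants, we find that $\cL(M')\cap\fb_M=\cL(M)$ for layers $M\subseteq M'$. Hence the transition maps in
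\[
Y=\varprojlim_M\Hom_{\Z_p}(\cL(M),\Z_p)
\]
are surjective. This $Y$ is a compact $\Lambda$-module, and its elements give $\Q_p$-linear forms on each $\fb_M$. Put
\[
\lVert x\rVert=\max_{y\in Y}\,\lvert y(x)\rvert.
\]
By the surjectivity, $\lVert x\rVert\leq1$ if and only if $x\in\cL(M)$.

\begin{lem}\label{lem:norms}
There is a constant $c\geq1$ such that the following hold for all layers $M$ and all $x\in\fb_M$.
\begin{enumerate}
\item[(i)] $\lVert x\rVert\leq c\lvert x\rvert$.
\item[(ii)] If $M/K$ is unramified at $v$, then $\lvert x\rvert\leq c\lVert x\rVert$.
\item[(iii)] If $x\in(\sigma-1)\fb_M$ with $\sigma$ deep at $v$, then $\lvert x\rvert\leq c\lVert x\rVert$.
\end{enumerate}
\end{lem}
\begin{proof}
The exponential of $B$ is defined over $K_v$ and converges on a ball of fixed radius. That ball in $\fb_M$ therefore lies in $\cL(M)$, which gives (i).

For (ii) and (iii) we may scale by a power of $p$. So it suffices to bound $\lvert x\rvert$, independently of $M$, when $x\in\cL(M)$. Over $K_v'$ we have $B\cong E^{\ell-1}$. Let $q$ be the Tate period of $E$, and $\log_q$ the branch of the logarithm with $\log_q(q)=0$. After a fixed change of basis over $K_v'$, each coordinate of $x$ at $w$ has the form $\log_q u$ with $u\in(M_wK_v')^\times$. Note that $\log(1+z)$ is bounded on every closed disc of radius less than $1$.

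In case (ii), $u^{\ord_vq}/q^{\ord_vu}$ is a unit in an unramified extension of $K_v$. Its logarithm is bounded, and hence so is $\log_qu$.

In case (iii), Lemma~\ref{lem:deep} shows that $\sigma$ fixes every $w\mid v$, and that the coordinates $\log(\sigma u/u)$ of $(\sigma-1)x$ are bounded. As $\sigma^p=1$ and $x\in(\sigma-1)\fb_M$, we have $\sum_{j=0}^{p-1}\sigma^jx=0$. Hence $px=\sum_j(1-\sigma^j)x$, and $\lvert px\rvert\leq\lvert(\sigma-1)x\rvert$.
\end{proof}

By a \emph{pair at $v$} we mean an abelian variety $A/K$ together with a surjective homomorphism $\phi:A\to B$ defined over $K_v$. Put
\[
X_A=\Hom(A(L),\Z_p)=\varprojlim_M\Hom(A(M),\Z_p).
\]
The maps $\log\circ\,\phi:A(M)\to\cL(M)$ induce a homomorphism of $\Lambda$-modules $Y\to X_A$. Let $N(A,\phi)$ be its kernel. It consists of the linear forms that vanish on all global points of $A$.

\begin{thm}\label{thm:crit}
Let $(A_i,\phi_i)$, for $1\leq i\leq r$, be pairs at $v$. Suppose that for some $a\geq0$,
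\begin{equation}\label{eqn:span}
p^aY\subseteq N(A_1,\phi_1)+\dots+N(A_r,\phi_r).
\end{equation}
Fix $e\in\fb$ with $\lvert e\rvert=1$, and $0<\varepsilon<p^{-a}c^{-2}$. Let $C/K$ be a smooth curve and $t\in K(C)$ a uniformizer at $P_0\in C(K)$. Let $f_i:C\to A_i$ be $K$-morphisms with $f_i(P_0)=0$ whose derivatives at $P_0$ satisfy
\begin{equation}\label{eqn:tangent}
\lvert d(\phi_i\circ f_i)(\partial/\partial t)-e\rvert\leq\varepsilon.
\end{equation}
Then $P_0$ has a neighbourhood $U$ in $C(\overline{K_v})$ with the following property. Let $M$ be any layer, and let $P\in C(M)$ lie in $U$ under every $K$-embedding $M\to\overline{K_v}$. Then
\begin{enumerate}
\item[(a)] if $M/K$ is unramified at $v$, we have $P=P_0$;
\item[(b)] if $\sigma\in\Gal(M/K)$ is deep at $v$, we have $\sigma P=P$.
\end{enumerate}
\end{thm}

\noindent \textbf{Remarks.}
\begin{enumerate}
\item[(i)] The neighbourhood $U$ does not depend on $M$.
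\item[(ii)] Condition \eqref{eqn:span} takes the place of the rank condition modulo $p$ in \cite[Section 4]{Sik}. We can allow the factor $p^a$ because we are free to shrink $U$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Near $P_0$, the function $\log\circ\,\phi_i\circ f_i$ is given by a convergent power series $F_i(t)$ with coefficients in $\fb$. By \eqref{eqn:tangent} we may choose a small disc $U$ around $P_0$ on which $t$ is injective and
\[
\lvert F_i(t')-F_i(t)-(t'-t)e\rvert\leq\varepsilon\lvert t'-t\rvert\qquad(1\leq i\leq r).
\]
Let $P'=P_0$ in case (a), and $P'=\sigma P$ in case (b). Then $P'$ also lies in $U$ under every $K$-embedding. Define elements of $\fb_M$ by
\[
x=e\otimes\bigl(t(P')-t(P)\bigr),\qquad x_i=\log\phi_i\bigl(f_i(P')-f_i(P)\bigr).
\]
The choice of $U$ gives $\lvert x-x_i\rvert\leq\varepsilon\lvert x\rvert$.

Let $y\in Y$, and write $p^ay=\sum y_i$ with $y_i\in N(A_i,\phi_i)$. Since $f_i(P')-f_i(P)\in A_i(L)$, we have $y_i(x_i)=0$. Thus $p^ay(x)=\sum y_i(x-x_i)$. Part (i) of Lemma~\ref{lem:norms} now gives
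\[
\lVert x\rVert\leq p^a\max_i\lVert x-x_i\rVert\leq p^ac\,\varepsilon\lvert x\rvert.
\]
On the other hand $\lvert x\rvert\leq c\lVert x\rVert$. This follows from part (ii) of that lemma in case (a). It follows from part (iii) in case (b), where $x=(\sigma-1)(e\otimes t(P))$. As $p^ac^2\varepsilon<1$, we conclude that $x=0$. Hence $t(P')=t(P)$, and so $P'=P$.
\end{proof}

\section{Twists with Small Selmer Groups}\label{sec:twist}

In this section we show that \eqref{eqn:span} can always be satisfied. Fix $m\geq1$. Put $n=p^m$, $O=R[\zeta_n]$ and $\pi=\zeta_n-1$. Then $O\otimes\Z_p$ is a discrete valuation ring with uniformizer $\pi$ and residue field $\F$.

The module $\F(\psi)$ carries an invariant perfect $\F_p$-bilinear form: $xy$ if $p$ is odd, and $\mathrm{Tr}(xy^2)$ if $p=2$. Together with the Weil pairing, it identifies $W$ with $\Hom(W,\mu_p)$. Local duality and the local Euler characteristic formula then give
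\begin{equation}\label{eqn:local}
\#H^1(K_\q,W)=\#H^0(K_\q,W)^2\qquad(\q\nmid p).
\end{equation}
For $v\mid p$, the Tate parametrization gives a submodule $W^+=\mu_p\otimes\F(\psi)$, which is its own annihilator. Put $W^-=W/W^+$.

Let $\Sel\subseteq H^1(K,W)$ be the group of classes that are unramified at all $\q\nmid p$ and map to zero in $H^1(K_v,W^-)$ for all $v\mid p$. It is a finite-dimensional $\F$-vector space. By (E3) and \eqref{eqn:local}, $H^1(K_\q,W)=0$ for $\q\in\Sigma$ not above $p$. So every local condition is its own annihilator under local duality. For a finite set $Q$ of places outside $\Sigma$, let $\Sel^Q$ be the group obtained by dropping the conditions at $Q$. Let $\Sel_Q$ be the subgroup of $\Sel$ of classes that are locally trivial at $Q$.

Let $F/K$ be the extension cut out by $E[p]$, $\psi$ and $\mu_n$.

\begin{lem}\label{lem:Q}
There is a finite set $Q$ of places outside $\Sigma$, each having a Frobenius element that agrees with $\tau$ on $F$, such that $\Sel_Q=0$ and $\Sel^Q=\Sel$.
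\end{lem}
\begin{proof}
The image of $\gamma$ in $\Gal(F/K)$ is central and acts on $W$ as a scalar other than $1$. Hence $H^1(\Gal(F/K),W)=0$. A cocycle $\xi$ representing a non-zero class of $\Sel$ therefore restricts to a non-zero equivariant homomorphism $G_F\to W$. Its image does not lie in the $\F$-line $(\tau-1)W$, because that line is not $G_K$-stable, by (E4). For $g\in G_F$ we have $\xi(g\tau)=\xi(g)+\xi(\tau)$. So we may choose $g$ with $\xi(g\tau)\notin(\tau-1)W$.

By Chebotarev's theorem there are infinitely many $\q\notin\Sigma$ with a Frobenius element that agrees with $g\tau$ on the extension of $F$ cut out by $\xi$. For such $\q$, the class of $\xi$ is non-zero in the one-dimensional space $H^1_{\ur}(K_\q,W)\cong W/(\tau-1)W$. Repeating this, we find $Q$ with $\#Q=\dim_\F\Sel$ and $\Sel_Q=0$.

The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} expresses the ratio of the orders of a Selmer group and its dual as a product of local factors. Comparing it for the dual pairs $(\Sel,\Sel)$ and $(\Sel^Q,\Sel_Q)$, and using \eqref{eqn:local}, we obtain
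\[
\frac{\#\Sel^Q}{\#\Sel_Q}=\prod_{\q\in Q}\frac{\#H^1(K_\q,W)}{\#H^1_{\ur}(K_\q,W)}=(\#\F)^{\#Q}=\#\Sel.
\]
Hence $\Sel^Q=\Sel$.
\end{proof}

\begin{lem}\label{lem:chi}
There are a character $\chi:G_K\to\mu_n\subset O^\times$ and a finite set $Q'$ of places, disjoint from $\Sigma\cup Q$, such that
\begin{enumerate}
\item[(i)] $\chi$ is trivial on $G_{K_v}$ for all $v\mid p$, and is unramified outside $Q\cup Q'$;
\item[(ii)] $\chi$ maps the inertia group at each $\q\in Q$ onto $\mu_n$;
\item[(iii)] $H^1(K_{\q'},W)=0$ for all $\q'\in Q'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega$ be the finite subgroup of $K^\times/K^{\times n}$ of classes whose valuations at all $\q\nmid p$ are divisible by $n$. Let $F'=K(\mu_n,\Omega^{1/n})$. This field is unramified outside $p$, so $\gamma$ fixes it.

For $\q\in Q$ let $g_\q$ be a Frobenius element as in Lemma~\ref{lem:Q}. Choose a place $\q'\notin\Sigma\cup Q$ with a Frobenius element $g_{\q'}$ that agrees with $g_\q\gamma$ on $FF'$. We take the places $\q'$ distinct, and let $Q'$ be the set of them. On $W$ the element $g_{\q'}$ acts as $\psi(\gamma)\tau$, which has no non-zero fixed vector. So \eqref{eqn:local} gives (iii).

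Both $g_\q$ and $g_{\q'}$ fix $\mu_n$. Hence $\lambda_\q(u)=g_\q(u^{1/n})/u^{1/n}$ defines a surjection from the units of $K_\q$ onto $\mu_n$, and likewise for $\q'$. Let $\mathbb I$ be the id\`ele group of $K$. Let $\mathbb U$ be the open subgroup of id\`eles that are units at all finite places not above $p$. Consider the character $\lambda=\prod_{\q\in Q}\lambda_\q\lambda_{\q'}^{-1}$ of $\mathbb U$.

Suppose that $u\in\mathbb U$ equals $\alpha z^n$ with $\alpha\in K^\times$ and $z\in\mathbb I$. Then $\alpha\in\Omega$. As $g_\q$ and $g_{\q'}$ agree on $F'$, we have $\lambda(u)=1$. So $\lambda$ is a character of the image of $\mathbb U$ in $\mathbb I/K^\times\mathbb I^n$. Extend it to the whole of this group of exponent $n$; the extension is continuous because $\mathbb U$ is open. By class field theory it gives a character $\chi$ satisfying (i) and (ii), once we identify the $n$-th roots of unity in $\overline K$ with those in $O$.
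\end{proof}

\begin{lem}\label{lem:X}
Let $A=E\otimes O(\psi\chi)$. Then $X_A$ is a finitely generated $\Lambda$-module, and $pX_A\subseteq\m^bX_A$ with $b=(p-1)p^{m-1}$.
\end{lem}
\begin{proof}
Let $D=A[p^\infty]$. As $\chi\equiv1\pmod\pi$, we have $D[\pi]\cong W$. Since $W^{G_K}=0$ and $G$ is pro-$p$, we have $H^0(L,D)=0$. Hence $H^1(L,D)^G=H^1(K,D)$, and the Kummer map identifies
\[
\cS=\bigl(A(L)\otimes\Q_p/\Z_p\bigr)^G
\]
with a subgroup of $H^1(K,D)$. We first describe its classes locally.

Outside $\Sigma\cup Q\cup Q'$, the extension $L/K$ is unramified and $A$ has good reduction. So the classes in $\cS$ are unramified there.

Let $v\mid p$, and let $D^-$ be the quotient of $D$ by $\mu_{p^\infty}\otimes O$. The group $G_{K_v}$ acts on $D^-$ through $\psi$. Over $L_wK_v'$ the variety $A$ is a power of a Tate curve, so its Kummer classes map to zero in $H^1(L_wK_v',D^-)$. Both restriction maps
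\[
H^1(K_v,D^-)\to H^1(L_w,D^-)\to H^1(L_wK_v',D^-)
\]
are injective: the first because $H^0(L_w,D^-)=0$, and the second because $\ell\neq p$. Thus $\cS$ maps to zero in $H^1(K_v,D^-)$.

Let $\q\in Q$. The inertia group $I_\q$ acts on $D$ through $\chi$, so $D^{I_\q}=W$ and $H^1(I_\q,D)\cong D/\pi D=0$. Therefore the natural map
\begin{equation}\label{eqn:iso}
H^1_{\ur}(K_\q,W)\longrightarrow H^1(K_\q,D)
\end{equation}
is an isomorphism.

We claim that $\cS\to\bigoplus_{\q\in Q}H^1(K_\q,D)$ is injective. If not, its kernel contains a non-zero class killed by $\pi$. This class comes from some $\xi\in H^1(K,W)$. Outside $\Sigma\cup Q\cup Q'$, inertia acts trivially on $D$, so $\xi$ is unramified. For $v\mid p$ the map $H^1(K_v,W^-)\to H^1(K_v,D^-)$ is injective, since $H^0(K_v,D^-)=0$. So $\xi$ maps to zero in $H^1(K_v,W^-)$. At the remaining places of $\Sigma\cup Q'$ we have $H^1(K_\q,W)=0$. Hence $\xi\in\Sel^Q=\Sel$. In particular $\xi$ is unramified at $Q$, and \eqref{eqn:iso} shows that $\xi\in\Sel_Q=0$. This proves the claim.

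By the claim and \eqref{eqn:iso}, $\cS$ is finite and killed by $\pi$. Its Pontryagin dual is $X_A/\mathfrak aX_A$, where $\mathfrak a\subseteq\m$ is the augmentation ideal of $\Lambda$. Thus the compact module $X_A$ is finitely generated, by Nakayama's lemma, and $\pi X_A\subseteq\m X_A$. The action of $O$ commutes with that of $\Lambda$, and $\pi^b$ divides $p$ in $O$. Hence $pX_A\subseteq\m^bX_A$.
\end{proof}

\begin{thm}\label{thm:span}
For every $v\mid p$ there are finitely many pairs at $v$ that satisfy \eqref{eqn:span} for some $a\geq0$.
\end{thm}
\begin{proof}
For $m\geq1$ let $A_m$ be the variety of Lemma~\ref{lem:X}. As $\chi$ is trivial on $G_{K_v}$, any $R$-linear surjection $O\to R$ gives a surjection $\phi_m:A_m\to B$ over $K_v$. Put $N_m=N(A_m,\phi_m)$. Then $Y/N_m$ embeds in $X_{A_m}$.

In particular $Y/N_1$ is noetherian, so $N=\sum_{m\geq1}N_m$ is the sum of finitely many $N_m$. Moreover $Y/N$ is a subquotient of every $X_{A_m}$. By Lemmas~\ref{lem:X} and~\ref{lem:alg}, it is killed by a power of $p$.
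\end{proof}

\section{A Curve with Finitely Many Points}\label{sec:proof}

We now prove Theorem~\ref{thm:main}.

\subsection{Construction of the Curve}
For each $v\mid p$ take pairs $(A_{v,i},\phi_{v,i})$ as in Theorem~\ref{thm:span}, and choose $e_v$ and $\varepsilon_v$ as in Theorem~\ref{thm:crit}. The map $d\phi_{v,i}$ is surjective and $K$ is dense in $K_v$. So there are $K$-rational vectors $\eta_{v,i}\in\Lie(A_{v,i})$ with
\[
\lvert d\phi_{v,i}(\eta_{v,i})-e_v\rvert\leq\varepsilon_v.
\]
They are non-zero, as $\varepsilon_v<1$.

Let $C_0$ be a smooth affine curve over $K$, locally closed in $\prod_{v,i}A_{v,i}$, that passes through the origin $P_0$ with tangent vector $(\eta_{v,i})$. Choose a uniformizer $t$ at $P_0$ such that $\partial/\partial t$ is this vector. For each $v$, Theorem~\ref{thm:crit} applies to the projections $C_0\to A_{v,i}$, and gives a neighbourhood $U_v$ of $P_0$.

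Let $z_1,\dots,z_N$ be generators of the coordinate ring of $C_0$ that vanish at $P_0$. Choose $\rho>0$ such that, for each $v\mid p$, the set $U_v$ contains all points with $\max_j\lvert z_j\rvert<\rho$. Choose $\alpha\in K^\times$ such that $\ell\nmid\ord_v\alpha$ and $\lvert\alpha\rvert_v>\rho^{-\ell}$ for all $v\mid p$. Let $C_1$ be the curve over $C_0$ defined by
\begin{equation}\label{eqn:cover}
s_j^\ell=1+\alpha z_j^\ell,\qquad s_j\neq0\qquad(1\leq j\leq N).
\end{equation}
Equations of this shape go back to Julia Robinson's definition of valuation rings. The curve $C_1$ is \'etale over $C_0$, hence smooth, and it has the $K$-rational point $(P_0,1,\dots,1)$.

\subsection{Its Points over $L$}
Let $P\in C_0(L)$ be the image of a point of $C_1(L)$. We show that $P=P_0$.

Fix a $K$-embedding $L\to\overline{K_v}$ with $v\mid p$. Since $G$ is pro-$p$, the valuation $\ord_v$ takes values in $\Z[1/p]$ on $L^\times$. If $z_j(P)\neq0$, then $\ord_v(\alpha z_j(P)^\ell)$ does not lie in $\ell\Z[1/p]$. So it is not zero. It is not negative either, for then \eqref{eqn:cover} would make it equal to $\ell\ord_v(s_j)$. Hence $\lvert z_j(P)\rvert<\rho$ for all $j$. Thus $P$ lies in $U_v$ under every such embedding.

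Let $M$ be the Galois closure of $K(P)$ over $k$; it is a layer. Suppose that $M/K$ ramifies at a place above $p$. Then some $\sigma_0\in\Gal(M/K)$ is deep at that place. The field $M$ is generated over $K$ by the elements $h(z_j(P))$ with $h\in\Gal(M/k)$, so $\sigma_0$ moves one of them. For this $h$, the element $\sigma=h^{-1}\sigma_0h$ moves $P$. As $K/k$ is Galois, $\sigma$ lies in $\Gal(M/K)$ and is again deep at some place above $p$. This contradicts part (b) of Theorem~\ref{thm:crit}.

So $M/K$ is unramified above $p$, and part (a) gives $P=P_0$. It follows that $C_1(L)$ is finite.

\subsection{Descent to $k$}
Let $V=\Res_{K/k}C_1$. This is a smooth variety of positive dimension with a $k$-rational point. The set $V(L)$ is the product of the sets of $L$-points of the conjugates of $C_1$ under $\Gal(K/k)$. Every element of $\Gal(K/k)$ extends to an automorphism of $L$, so each of these sets is finite.

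Choose an irreducible curve in $V$, defined over $k$, that passes through a $k$-rational point and is smooth there. It is then absolutely irreducible. Its smooth projective model $C$ has a $k$-rational point, and $C(L)$ is finite. This completes the proof of Theorem~\ref{thm:main}.

\bigskip

\noindent {\bf Remarks.}
\begin{enumerate}
\item[(i)] The hypothesis that the Galois group is a $p$-adic Lie group is used in Lemmas~\ref{lem:deep} and~\ref{lem:alg}, and in the noetherian property of $\Lambda$. Finite ramification is used to make $\Sigma$ finite. The argument says nothing about the maximal abelian extension of $\Q$.
\item[(ii)] The curve depends on $L$. The appeal to the noetherian property in Theorem~\ref{thm:span} gives no bound for its genus. In particular, we do not prove that \emph{every} curve of genus at least $2$ has finitely many points over $k(\mu_{p^\infty})$, which would follow from Mazur's conjecture.
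\end{enumerate}

\end{document}
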